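\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Abb}{\mathbb A}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Qbb}{\mathbb Q}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\cA}{\mathscr A}
\newcommand{\cH}{\mathscr H}
\newcommand{\cL}{\mathscr L}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathscr O}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\Gr}{Gr}

\title[Mixed Hodge numbers in singly exponential time]
{The mixed Hodge numbers of a quasi-projective variety in singly exponential time}
\author{Claude}
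\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mixed Hodge structure on the cohomology of a singular variety is defined by
resolving its singularities. We show that its Hodge numbers can be found without
doing so: a deterministic algorithm computes all the numbers $h^{p,q}(H^k_c(X))$
of an arbitrary quasi-projective variety $X$, given by equations over $\Zbb$, in
singly exponential time. The problem is reduced to the complement of a
hypersurface, whose $V$-filtration we determine by linear algebra.

The algorithm also runs in polynomial space, and it yields the Hodge numbers of
the intersection cohomology of any projective hypersurface.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{}
This paper gives a singly exponential algorithm for the {\em mixed Hodge
numbers\/} of a complex variety, with no restriction on its dimension or its
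singularities. We begin with some background; the result is stated
in~\S\ref{ss:result}.

\subsection{}
By Deligne's theory (\cite{Del}), the compactly supported cohomology of a complex
variety $X$ carries a weight filtration $W$ and a Hodge filtration~$F$. The mixed
Hodge numbers of $X$ are the integers
\[
h^{p,q}(H^k_c(X))=\dim \Gr_F^p\Gr^W_{p+q}H^k_c(X,\Cbb).
\]
They determine the Betti numbers, and also invariants that are not topological,
such as the Hodge--Deligne polynomial
$\sum(-1)^kh^{p,q}(H^k_c(X))\,\xi^p\eta^q$, the virtual Poincar\'e polynomial, and
the $\chi_y$-genus. (Varieties are allowed to be reducible.)

Suppose $X$ is described by $r$ polynomials of degree $d$ in $n$ variables, with
integer coefficients of $L$ bits. An algorithm is {\em singly exponential\/} if it
takes $L^{O(1)}(rd)^{n^{O(1)}}$ bit operations. Dimension and degree can be
computed within this bound. The problem is whether the same is true of the
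invariants listed above.

\subsection{}
The published singly exponential algorithms known to us either concern
topological invariants or assume smoothness. They include algorithms for the
Euler characteristic (\cite{BCL}), for a fixed number of Betti numbers of a
semialgebraic set (\cite{Bas}), and for the de~Rham cohomology of a smooth
projective variety (\cite{Sch12}). The complexity of Betti numbers in general is
taken up by B\"urgisser and Cucker in~\cite{BC}, and Scheiblechner proved that
it is already PSPACE-hard to decide whether a complex projective variety is
connected (\cite{Sch07}).

For the filtrations $F$ and $W$ there are methods for special classes of input:
Danilov and Khovanski\u{\i} treat equations that are nondegenerate for their
Newton polyhedra (\cite{DK}), and Schulze treats isolated hypersurface
singularities (\cite{Schu}). In general one can follow the definition, but the
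complexity bound for resolution of singularities in~\cite{BGMW} is not even
elementary. Alternatively, one can use Gr\"obner bases in the Weyl algebra, which
compute the cohomology of complements (\cite{OT}, \cite{Wal}) and Hodge ideals
(\cite{Bla}); these algorithms do not come with singly exponential bounds. The
order of the pole is no substitute for $F$, since for singular hypersurfaces
one filtration is only contained in the other (\cite{DD}). To our knowledge, no
singly exponential bound was known for the mixed Hodge numbers, or even for the
Hodge--Deligne polynomial.

\subsection{}\label{ss:result}
Let $F_1,\dots,F_r,G_1,\dots,G_r\in\Zbb[x_0,\dots,x_n]$ be forms of positive
degrees at most $d$, where $d\ge2$, with coefficients of at most $L$ bits. Let
\[
X=\{F_1=\dots=F_r=0\}\smallsetminus\{G_1=\dots=G_r=0\}\subseteq\Pbb^n_\Cbb.
\]

\begin{theorem}\label{thm:intro}
There is a deterministic algorithm that computes $h^{p,q}(H^k_c(X))$ for all
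$p,q,k$ in $L^{O(1)}\,r^{O(n)}\,(nd)^{O(n^4)}$ bit operations.
\end{theorem}

If $X$ is projective, these are the mixed Hodge numbers of $H^k(X)$. If $X$ is
smooth and equidimensional, the latter follow by Poincar\'e duality. In all cases
one obtains the Hodge--Deligne polynomial. We will also see that the algorithm
needs only polynomial space, so that comparing a mixed Hodge number with a given
integer is a PSPACE-complete problem (Corollary~\ref{cor:pspace}).

\subsection{}\label{ss:exa}
The main step is to compute the Kashiwara--Malgrange filtration of a
polynomial~$f$. The case $f=x^2$ shows the mechanism. The filtration lives on
$B=\Cbb[x,\tau]$, on which $\partial$ acts as $\partial/\partial x-2x\tau$ and $t$
acts as $x^2-\partial/\partial\tau$. It is indexed by the eigenvalues of
$\theta=\tau t$. Adjoin a parameter $s$ and consider the operator
\[
z=\partial+x^3+sx.
\]
Because of the term $x^3$, the space $B[s]$ is a {\em free\/} module over
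$\Cbb[z,s,\tau]$, with basis $1,x,x^2$. Hence the elements $t^j\cdot1$,
$0\le j\le3$, satisfy a linear relation, which Cramer's rule produces. With
$c=s-2\tau$ it is
\[
\big((t+c)(t^2+ct+1)-z^2\big)\cdot1=0.
\]
Put $u=\tau^{-1}$, so that $t=u\theta$. If we multiply the operator by $u$ and
then set $u=0$, what remains is $4\theta-2$. Its root $\frac12$ is the order of
the element $1$ in the filtration, that is, the log canonical threshold of $x^2$.

For $f$ of degree $d$ in $n$ variables, the same device gives a free module of
rank $(d+1)^n$, however bad the singularities of $f$ may be. What has to be proved
is that no information is lost when $z$ and $s$ are treated as scalars.

\subsection{}
In~\S\ref{s:stat} we attach finite complexes of differential forms to a
homogeneous polynomial, state the main theorem about them
(Theorem~\ref{thm:main}), and deduce Theorem~\ref{thm:intro}. The deduction uses
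the Cayley trick, which replaces equations $f_i$ by the single polynomial
$\sum y_if_i$. This is how Aluffi (\cite{Alu}) and Musta\c{t}\u{a} (\cite{Mus})
pass from hypersurfaces to arbitrary subschemes, for characteristic classes and
for Bernstein--Sato polynomials respectively.

The main theorem is proved in~\S\ref{s:proof}. Its Hodge-theoretic half rests on
Saito's mixed Hodge modules (\cite{Sai88}, \cite{Sai90}) and on formulas of
Musta\c{t}\u{a}--Popa and Olano (\cite{MP20}, \cite{Ola}). The algorithmic half
uses two classical ideas from the theory of isolated critical points: the
Brieskorn lattice of a tame polynomial is free, and the $V$-filtration can be read
from the Fourier transform at infinity (see~\cite{Sab06}).
Section~\ref{s:appl} treats polynomial space and intersection cohomology.

\subsection{}
We have not tried to optimize the exponents, and the algorithm is not meant to be
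practical. Theorem~\ref{thm:intro} does not cover the {\em ordinary\/} cohomology
of a variety that is both singular and noncompact.

\section{Statement}\label{s:stat}

\subsection{Preliminaries}\label{ss:prel}
Time is measured in bit operations. We will use the following standard fact.
\begin{itemize}
\item[(LA)] Let $A$ be a matrix with at most $\Lambda\ge2$ rows and columns, whose
entries are integer polynomials in $v\ge0$ variables, of degree at most $\Lambda$
and with coefficients of at most $L$ bits. The rank of $A$ over the field of
fractions, and polynomial bases for the kernels of $A$ and of its transpose, can
be computed in time $(L\Lambda^{v+1})^{O(1)}$.
\end{itemize}
Indeed, such bases are given by minors of $A$. The minors have degree at most
$\Lambda^2$ and coefficients of bit length polynomial in $L,\Lambda,v$, so
substituting suitable powers of $2$ for the variables reduces the problem to a
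matrix of integers.

Let $f\in\Cbb[x]=\Cbb[x_1,\dots,x_n]$ be nonconstant, and let $D$ be the Weyl
algebra generated by the $x_i$ and $\partial_i$. The direct image of $\Cbb[x]$
under the graph embedding of $f$ is the space $B=\Cbb[x,\tau]$ with the operators
\[
\partial_i=\frac{\partial}{\partial x_i}-\frac{\partial f}{\partial x_i}\,\tau,
\qquad t=f-\frac{\partial}{\partial\tau},\qquad \partial_t=\tau.
\]
Both $t$ and $\tau$ commute with $D$. Set $\theta=\tau t$; then $t\tau=\theta-1$
and $\theta\tau=\tau(\theta-1)$.

The {\em $V$-filtration\/} of Kashiwara and Malgrange is a decreasing, exhaustive,
left continuous filtration of $B$ by $D$-submodules $V^\alpha$, $\alpha\in\Qbb$,
with a discrete set of jumps. It has the following properties (see \cite{Sab87},
\cite[\S3.1]{Sai88}, \cite[\S2]{MP20}).
\begin{itemize}
\item[(V1)] $\tau V^\alpha\subseteq V^{\alpha-1}$ and
$tV^\alpha\subseteq V^{\alpha+1}$, the latter with equality if $\alpha>0$.
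\item[(V2)] $\theta-\alpha$ is nilpotent on $\Gr_V^\alpha=V^\alpha/V^{>\alpha}$.
\item[(V3)] $\Cbb[x]\subseteq V^{>0}$.
\item[(V4)] For each $w\in V^\alpha$ there is a nonzero polynomial $b$, all of
whose roots are rational and $\ge\alpha$, such that
$b(\theta)w\in\sum_{i\ge1}D[\theta]\,t^iw$.
\end{itemize}

\subsection{The complexes $C_{p,l}$}\label{ss:complex}
Now assume that $f$ is homogeneous and squarefree of degree $d\ge2$. Let
$U_f=\{f\ne0\}\subseteq\Abb^n$ and $M=\Cbb[x][f^{-1}]$, and define
\[
\varepsilon:B\to M,\qquad \sum_jg_j\tau^j\mapsto\sum_jj!\,g_jf^{-j-1}.
\]
For integers $q\ge0$ and $l\ge1$, let
\begin{equation}\label{eq:Mql}
M_{q,l}=\varepsilon\big(\{v\in V^1:\ \deg_\tau v\le q,\quad
\theta^{l-1}\tau v\in V^{>0}\}\big).
\end{equation}
Define $M_{q,\infty}$ by omitting the last condition. Let $M_{q,0}=\Cbb[x]$ for
$q\ge0$, and $M_{q,l}=0$ for $q<0$.

\begin{defin}
For $p\ge0$ and $0\le l\le\infty$, we denote by $C^j_{p,l}$ the space of forms
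$\sum_{|J|=j}g_J\,dx_J$ whose coefficients $g_J$ belong to $M_{j-p,l}$ and are
homogeneous of degree $-j$.
\end{defin}

These forms have poles of order at most $n+1$, so $\dim C^j_{p,l}\le(nd)^{O(n)}$.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $f\in\Zbb[x_1,\dots,x_n]$ be homogeneous and squarefree of degree $d\ge2$,
with coefficients of at most $L$ bits.
\begin{itemize}
\item[(a)] Each $C_{p,l}$ is a subcomplex of the de~Rham complex of $U_f$. We have
$H^k(C_{0,\infty})=H^k(U_f,\Cbb)$, and the image of $H^k(C_{p,l})$ in this space
is $F^p\cap W_{k+l}$.
\item[(b)] Bases with integer coefficients for all $C^j_{p,l}$ with
$0\le p\le n$ and $l\in\{0,\dots,n,\infty\}$ can be computed in time
$L^{O(1)}(nd)^{O(n^2)}$.
\end{itemize}
\end{theorem}

We prove this in~\S\ref{s:proof}. First we give an example and draw the
consequences.

\begin{example}
Let $f=x_1^3+x_2^3+x_3^3$, defining the elliptic curve $Z\subseteq\Pbb^2$. The
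largest root of the Bernstein--Sato polynomial of $f$ is $-1$, with multiplicity
two. Thus $1\in V^1$ and $\theta\tau\cdot1\in V^{>0}$, so that
$dx_1\,dx_2\,dx_3/f$ lies in $C^3_{3,2}$. By the theorem its class lies in
$F^3\cap W_5$. This agrees with the isomorphism $H^3(U_f)\cong H^1(Z)(-2)$.
\end{example}

\begin{corol}\label{cor:hyp}
The mixed Hodge numbers of $H^*(U_f)$ can be computed in time
$L^{O(1)}(nd)^{O(n^2)}$.
\end{corol}

\begin{proof}
The group $H^k(U_f)$ vanishes for $k>n$, has $F^{k+1}=0$, and has weights between
$k$ and $2k$. So Theorem~\ref{thm:main} and (LA) give all the numbers
$\phi(p,w)=\dim(F^p\cap W_w)$. With $w=p+q$ we have
\[
h^{p,q}=\phi(p,w)-\phi(p+1,w)-\phi(p,w-1)+\phi(p+1,w-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
{\em Step 1: few equations.} For $c\in\Zbb$ let $F^{(c)}=\sum_ic^{i-1}F_i$. We
claim that some $n+2$ of the polynomials $F^{(c)}$, $1\le c\le rd^{n+1}$, have the
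same zero set in $\Abb^{n+1}$ as the $F_i$. Choose them one at a time. By
B\'ezout's inequality, the zero set of those already chosen has at most $d^{n+1}$
components. On a component not contained in $\{F_1=\dots=F_r=0\}$, at most $r-1$
of the $F^{(c)}$ vanish identically. So the next choice can be made to cut all such
components properly, and after $n+2$ choices none is left.

We find such a tuple by trying all of them. A tuple works if, for each $i$, its
members have no common zero with $1-vF_i$, where $v$ is a new variable. By the
effective Nullstellensatz (\cite{Kol}), this holds if and only if $1$ is a
combination of these polynomials with coefficients of degree at most
$(d+1)^{n+2}$, which we test by (LA). Do the same for the $G_i$. This step takes
time $L^{O(1)}r^{O(n)}d^{O(n^2)}$. Call the resulting polynomials $F'_i$, $G'_i$,
$1\le i\le n+2$.

{\em Step 2: an affine model.} We use Jouanolou's device. The
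$(n+1)\times(n+1)$ matrices $P$ with $P^2=P$ and $\operatorname{tr}P=1$ form an
$\Abb^n$-bundle over $\Pbb^n$, by the map sending $P$ to its image. Let
$P_0,\dots,P_n$ be the columns of $P$, and define an affine variety $X'$ by the
further equations
\[
F'_i(P_j)=0\ \text{ for all $i,j$},\qquad \sum_{i,j}v_{ij}\,G'_i(P_j)=1,
\]
where the $v_{ij}$ are new variables. Then $X'\to X$ is a composition of two
Zariski locally trivial bundles of affine spaces, of total relative dimension
$\rho=n+(n+1)(n+2)-1$. Hence $H_c^{k+2\rho}(X')\cong H^k_c(X)(-\rho)$.

{\em Step 3: one equation.} Embed the ambient space of $X'$ as the hyperplane
$x_1=0$ in $\Abb^a$. Then $X'$ is defined in $\Abb^a$ by polynomials
$f_1=x_1,f_2,\dots,f_e$, of which only the first involves $x_1$, and both $a$ and
$e$ are $O(n^2)$. Let $O=\Abb^a\smallsetminus X'$. The exact sequence of compactly
supported cohomology and Poincar\'e duality on $O$ give
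\begin{equation}\label{eq:alex}
h^{p,q}(H^k_c(X'))=h^{a-p,a-q}(H^{2a-k-1}(O))\qquad(k\le2a-2),
\end{equation}
and $H^k_c(X')=0$ for larger $k$.

Let $g=\sum y_if_i$. It is squarefree, because a repeated factor would divide both
$\partial g/\partial y_1=x_1$ and $\partial g/\partial x_1=y_1$. The map
$(x,y)\mapsto(x,g)$ makes $\{g\ne0\}$ an $\Abb^{e-1}$-bundle over
$O\times\Cbb^*$. Let $f$ be $x_0$ times the homogenization of $g$ with respect to
a new variable $x_0$. Then $f$ is homogeneous and squarefree, and
$U_f\cong\{g\ne0\}\times\Cbb^*$. By the K\"unneth formula,
\[
\sum h^{p,q}(H^k(U_f))\,\xi^p\eta^qT^k=
(1+\xi\eta T)^2\sum h^{p,q}(H^k(O))\,\xi^p\eta^qT^k.
\]
The polynomial $f$ has $O(n^2)$ variables, degree at most $d+3$, and coefficients
of $L+O(rn\log(rd))$ bits. Corollary~\ref{cor:hyp} computes the left-hand side
within the stated time. Divide by $(1+\xi\eta T)^2$ and apply~\eqref{eq:alex}.
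\end{proof}

\section{Proof}\label{s:proof}

\subsection{}
Part (a) of Theorem~\ref{thm:main} is proved in~\S\ref{ss:hodge}. For part (b), we
introduce the free module in~\S\ref{ss:free} and attach a polynomial $\beta_w$ to
each of its elements in~\S\ref{ss:indicial}. In~\S\ref{ss:criterion} these
polynomials turn membership in $V^\alpha$ into a linear system of controlled size,
and in~\S\ref{ss:count} we estimate the cost of solving it.

\subsection{The two filtrations}\label{ss:hodge}
Let $f$ be as in Theorem~\ref{thm:main}. The left $D$-module $M$ underlies the
mixed Hodge module obtained as the direct image of $\Qbb^H_{U_f}[n]$. So it has a
Hodge filtration $F_q$, starting at $q=0$, and a weight filtration, starting with
$W_nM=\Cbb[x]$. We put $W_\infty M=M$.

By \cite[Theorem~A$'$]{MP20}, $F_qM$ is the image under $\varepsilon$ of the
elements $v\in V^1$ with $\deg_\tau v\le q$. By \cite[Theorem~A]{Ola},
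$F_qW_{n+l}M$ is the image of those $v$ that also satisfy $(t\tau)^lv\in V^{>1}$.
Now $(t\tau)^l=t\,\theta^{l-1}\tau$ for $l\ge1$, the operator $t$ is injective
on~$B$, and $tV^{>0}=V^{>1}$. Therefore
\begin{equation}\label{eq:FW}
M_{q,l}=F_qW_{n+l}M.
\end{equation}

We also need a vanishing statement. The argument is the one used for Hodge ideals
in~\cite{MP19}.

\begin{lemma}\label{lem:van}
Let $(\cN,F)$ be a filtered left $D$-module underlying a mixed Hodge module on
$\Pbb^n$. Then $H^i(\Pbb^n,F_q\cN(m))=0$ for $i>0$, $m\ge-n$, and all~$q$.
\end{lemma}

\begin{proof}
It suffices to treat $\Gr^F_q\cN$. This is zero for $q\ll0$, and we use induction
on $q$. Let $c=m+n+1\ge1$, and consider the complex
\[
\Gr^F_{q-n}\cN(c)\to\Omega^1\otimes\Gr^F_{q-n+1}\cN(c)\to\cdots\to
\Omega^n\otimes\Gr^F_q\cN(c)
\]
in degrees $0,\dots,n$. By Saito's vanishing theorem
(\cite[Proposition~2.33]{Sai90}) it has no hypercohomology in degrees $>n$. The
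Koszul complex is a finite left resolution of $\Omega^j(c)$ by sums of line
bundles $\cO(m')$ with $m'\ge-n$. So by induction no term except possibly the last
has higher cohomology. Hence the last term, which is $\Gr^F_q\cN(m)$, has none
either.
\end{proof}

For a mixed Hodge module $N$ on $\Abb^n$, write $\sH^k(N)$ for the mixed Hodge
structure $H^{k-n}(\Abb^n,N)$. Its complex vector space is the $k$-th cohomology
of the global de~Rham complex $\Omega^\bullet\otimes N$, placed in degrees
$0,\dots,n$. In particular $\sH^k(M)=H^k(U_f)$.

\begin{prop}\label{prop:hodge}
Let $N=W_{n+l}M$, where $0\le l\le\infty$. The inclusion
$C_{p,l}\subseteq\Omega^\bullet\otimes N$ induces an isomorphism
$H^k(C_{p,l})\cong F^p\sH^k(N)$.
\end{prop}

\begin{proof}
By~\eqref{eq:FW}, $C_{p,l}$ is a subcomplex. Let $H=\Pbb^n\smallsetminus\Abb^n$,
let $\overline Z\subseteq\Pbb^n$ be the closure of $\{f=0\}$, and let
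$\cN=W_{n+l}\,\cO_{\Pbb^n}(*\overline Z)$. Projection from the origin makes
$\Pbb^n\smallsetminus\{0\}$ a line bundle over $H$, with zero section $H$, and
$\overline Z\smallsetminus\{0\}$ is a union of fibers. So near a point of $H$,
the module $\cN$ is the external product of a mixed Hodge module on $H$ with
$\cO_{\Abb^1}$. The direct image $\cN(*H)$ of $N$ is obtained there by replacing
the second factor with $\cO_{\Abb^1}(*0)$.

On $\Abb^1$, the logarithmic de~Rham complex is filtered quasi-isomorphic to the
de~Rham complex of $\cO_{\Abb^1}(*0)$. Taking external products, we see that
$\Omega^\bullet(\log H)\otimes\cN\to\Omega^\bullet\otimes\cN(*H)$ is a filtered
quasi-isomorphism. Strictness of direct images under projective morphisms
(\cite{Sai88}, \cite{Sai90}) now gives
\[
F^p\sH^k(N)=\mathbb H^k\big(\Pbb^n,\
\Omega^\bullet(\log H)\otimes F_{\bullet-p}\cN\big).
\]

The bundle $\Omega^j(\log H)$ is a direct sum of copies of $\cO(-j)$, one for each
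form $dx_J$. Since $j\le n$, Lemma~\ref{lem:van} shows that the hypercohomology is
computed by the complex of global sections. By the product structure along~$H$,
these sections are the forms $\sum g_J\,dx_J$ in which $g_J\in F_{j-p}N$ has all
its homogeneous components in degrees $\le-j$.

Give $x_i$ and $dx_i$ degree $1$. The cohomology of the complex of global sections
is graded, and it injects into the cohomology of $\Omega^\bullet\otimes N$. The
latter is concentrated in degree zero, by Cartan's formula for the Euler vector
field. Hence only the part of degree zero contributes, and this part is $C_{p,l}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(a)}]
The case $p=0$, $l=\infty$ of the proposition gives
$H^k(C_{0,\infty})=H^k(U_f,\Cbb)$.

Away from the origin, $Q=\Gr^W_{n+l}M$ is pulled back from $\Pbb^{n-1}$ (up to a
shift). The underlying complex is therefore conic, and its global cohomology maps
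isomorphically to its stalk cohomology at the origin
(\cite[Proposition~3.7.5]{KS}). Direct images do not lower weights and inverse
images do not raise them (\cite[\S4.5]{Sai90}), so $\sH^k(Q)$ is pure of weight
$k+l$.

It follows that $\sH^k(W_{n+l}M)$ has weights $\le k+l$, and that
$\sH^k(M/W_{n+l}M)$ has weights $>k+l$. So the image of $\sH^k(W_{n+l}M)$ in
$H^k(U_f)$ is $W_{k+l}$. Morphisms of mixed Hodge structures are strict for $F$,
so the image of $F^p\sH^k(W_{n+l}M)$ is $F^p\cap W_{k+l}$. Apply
Proposition~\ref{prop:hodge}.
\end{proof}

\subsection{A free module}\label{ss:free}
Until the end of the proof of Proposition~\ref{prop:V}, $f\in\Zbb[x]$ is any
nonconstant polynomial of degree at most $d$, where $d\ge2$, with coefficients of
at most $L$ bits. Introduce parameters $s=(s_1,\dots,s_n)$ and set
\[
z_i=\partial_i+x_i^{d+1}+s_ix_i\in D[s],\qquad \mu=(d+1)^n.
\]
The $z_i$ commute with each other. Thus for every $D$-module $N$, the space
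$N[s]=N\otimes_\Cbb\Cbb[s]$ is a module over the polynomial ring $S=\Cbb[z,s]$ in
$2n$ variables. On $B[s]$ this action commutes with $\tau$ and $\theta$.

\begin{lemma}\label{lem:free}
The $\mu$ monomials $x^a$ with $0\le a_i\le d$ form a basis of $B[s]$ over
$S[\tau]$. If an element has total degree at most $m$ in $x,s,\tau$, then its
coordinates have total degree at most $m$.
\end{lemma}

\begin{proof}
The operator $z_i$ is multiplication by $x_i^{d+1}$ plus an operator that raises
total degree by at most $d$. Therefore
\begin{equation}\label{eq:triang}
z^\kappa s^\lambda\tau^j\cdot x^a=x^{(d+1)\kappa+a}s^\lambda\tau^j+
\text{terms of lower total degree}.
\end{equation}
Every monomial occurs exactly once as a leading term.
\end{proof}

The next lemma is the reason for the parameters $s_i$. We will apply it to the
modules $\Gr^\alpha_V$.

\begin{lemma}\label{lem:tors}
For every $D$-module $N$, the $S$-module $N[s]$ is torsion-free.
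\end{lemma}

\begin{proof}
Let $H_i$ be the operator $\partial/\partial s_i$ on $N[s]$. For $q\in S$ write
$q_i=\partial q/\partial z_i$. We have $[x_i,q]=-q_i$. The operator $H_i+x_i^2/2$
commutes with every $z_j$, so its commutator with $q$ is
$\partial q/\partial s_i\in S$. It follows that $[[H_i,q],q]=-q_i^2$, and hence
\begin{equation}\label{eq:comm}
H_i\,q^j=q^jH_i+j\,q^{j-1}[H_i,q]-\binom j2q^{j-2}q_i^2.
\end{equation}

Suppose $N[s]$ has torsion. Let $\mathfrak p$ be maximal among the annihilators of
nonzero elements; it is a nonzero prime ideal. Let $T\ne0$ be the submodule of
elements killed by a power of $\mathfrak p$. Every nonzero element of $T$ has a
nonzero multiple killed by $\mathfrak p$, so by maximality its annihilator is
contained in~$\mathfrak p$.

Since the triple commutator of $H_i$ with $q$ vanishes, $q^jv=0$ implies
$q^{j+2}H_iv=0$. So $T$ is stable under the $H_i$. These operators commute and are
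locally nilpotent, hence some nonzero $v\in T$ is killed by all of them.

Take $q\in\mathfrak p$, and let $m\ge1$ be least with $q^mv=0$.
Apply~\eqref{eq:comm} to $v$ with $j=m$ and multiply by $q$; then apply it with
$j=m+1$. The results are
\[
q^m[H_i,q]\,v=\frac{m-1}2\,q_i^2\,q^{m-1}v,\qquad
q^m[H_i,q]\,v=\frac m2\,q_i^2\,q^{m-1}v.
\]
Thus $q_i^2$ kills $q^{m-1}v\ne0$, and so $q_i\in\mathfrak p$. We have shown that
$\mathfrak p$ is stable under all $\partial/\partial z_i$. It therefore contains a
nonzero element of $\Cbb[s]$. This is impossible, because $N[s]$ is free over
$\Cbb[s]$.
\end{proof}

\subsection{Indicial polynomials}\label{ss:indicial}
Let $K=\Cbb(z,s)$ and $u=\tau^{-1}$, and set
\[
\cH=K[u,u^{-1}]\otimes_{S[\tau]}B[s].
\]
This is a free $K[u,u^{-1}]$-module of rank $\mu$ containing $B[s]$. The operator
$\theta$ extends $K$-linearly to $\cH$, with $\theta u=u(\theta+1)$ and
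$t=u\theta$. The operators $x_i$ extend by the rule
$[x_i,q]=-\partial q/\partial z_i$ for $q\in K$, and they commute with $u$ and
$\theta$. The action of $D$ is recovered from
$\partial_i=z_i-x_i^{d+1}-s_ix_i$.

Let $\cA$ be the $K$-algebra generated by $u,\theta$ with the relation
$\theta u=u(\theta+1)$. It is a Noetherian domain, $u\cA=\cA u$, and
$\cA/u\cA=K[\theta]$. Let $\cA_e$ be the $K$-span of the $u^i\theta^j$ with
$0\le i,j\le e$, so that $\cA_e\cA_{e'}\subseteq\cA_{e+e'}$.

Fix $m\ge1$. Let $B_{\le m}\subseteq B$ be the space of polynomials of total degree
at most $m$ in $x,\tau$, and put
\[
\Delta=\mu\,(m+\mu(d+1)).
\]

\begin{lemma}\label{lem:ind}
Let $w\in B_{\le m}$. The ideal $\{b\in K[\theta]:b(\theta)w\in u\cA w\}$ is
nonzero. Its monic generator $\beta_w$ has degree at most $\mu$, and
\[
\beta_w(\theta)\,w\in u\,\cA_\Delta\,w.
\]
\end{lemma}

\begin{proof}
The operator $\theta$ raises total degree by at most $d+1$. By
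Lemma~\ref{lem:free}, the coordinates of $w,\theta w,\dots,\theta^\mu w$ have
degree at most $m+\mu(d+1)$. Let $k\le\mu$ be least such that $w,\dots,\theta^kw$
are dependent over $K(\tau)$. Cramer's rule gives a relation whose coefficients
lie in $S[\tau]$ and have degree at most $\Delta$. Multiplying it on the left by a
power of $u$, we get $P_w\in\cA_\Delta$ with $P_w\notin u\cA$ and $P_ww=0$. It is
enough to show that the class $\overline P_w\in K[\theta]$ generates the ideal.

The ideal consists of the classes $\overline P$ of the operators $P\in\cA$ with
$Pw=0$. Since $P_w$ has least degree in $\theta$, division with remainder over
$K(u)$ gives $gP=QP_w$, with $0\ne g\in K[u]$ and $Q\in\cA$. If $u$ divides $g$,
then $\overline Q\,\overline P_w=0$; so $Q\in u\cA$ and we can cancel $u$. We may
therefore assume $g(0)\ne0$, and then $\overline P_w$ divides $\overline P$.
\end{proof}

The relation in (V4) has coefficients in $D$, which are not available in $\cA$.
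So $\beta_w$ need not divide the polynomial $b$ appearing there. It satisfies the
same lower bound nonetheless.

\begin{lemma}\label{lem:roots}
If $w\in V^\alpha$, then all roots of $\beta_w$ in an algebraic closure of $K$ are
rational numbers $\ge\alpha$.
\end{lemma}

\begin{proof}
Let $\cL\subseteq\cH$ be the $\cA$-module generated by the basis $x^a$, so that
$\cH=\bigcup_ju^{-j}\cL$. By Lemma~\ref{lem:ind}, some nonzero
$\varphi\in K[\theta]$ kills $\cL/u\cL$. Then $\varphi(\theta-i)$ kills
$u^i\cL/u^{i+1}\cL$. A monic irreducible $\pi\in K[\theta]$ divides only finitely
many of the $\varphi(\theta-i)$, $i\in\Zbb$. Hence each $\cH/u^j\cL$ is a torsion
$K[\theta]$-module whose $\pi$-primary part is killed by a power of $\pi$. It
follows that
\[
Z_\pi=\bigcap_{j,k\ge0}\big(\pi^k\cH+u^j\cL\big)
\]
is the set of elements whose $\pi$-primary component vanishes in every
$\cH/u^j\cL$.

The $K[\theta]$-module $Z_\pi$ is stable under $D$. Indeed, the commutation rule
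for $x_i$ gives $x_i\pi^{k+1}\cH\subseteq\pi^k\cH$. It also gives
$x_i\cL\subseteq u^{-c}\cL$ as soon as $u^{-c}\cL$ contains $\cL$ and all the
$x_ix^a$. So $Z_\pi$ is stable under $x_i$, and hence under $\partial_i$.
Moreover, writing $\pi_i(\theta)=\pi(\theta+i)$, we have $\pi u^i=u^i\pi_i$, and so
\begin{equation}\label{eq:shift}
u^iw\in Z_\pi\iff w\in Z_{\pi_i}.
\end{equation}

Now let $\pi$ divide $\beta_w$. We claim that $w\notin Z_{\pi_i}$ for some
$i\ge0$. Otherwise $\cA w\subseteq Z_\pi$ by~\eqref{eq:shift}, so that no module
$\cA w/(\cA w\cap u^j\cL)$ has a $\pi$-primary part. The Rees algebra of $u\cA$ is
a skew polynomial ring over $\cA$, hence Noetherian, and the Artin--Rees lemma
gives $\cA w\cap u^j\cL\subseteq u\cA w$ for large $j$. Then
$\cA w/u\cA w\cong K[\theta]/(\beta_w)$ has no $\pi$-primary part either, a
contradiction.

Choose $c$ with $w\in u^{-c}\cL$. For large $i$, the polynomial $\pi_i$ divides
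none of the $\varphi(\theta-j)$ with $j\ge-c$, so $w\in Z_{\pi_i}$. There is
therefore a largest $i\ge0$ with $w\notin Z_{\pi_i}$. By~\eqref{eq:shift},
$u^jw\in Z_{\pi_i}$ for all $j\ge1$. Let $b$ be as in (V4). Since
$t^j\in\Cbb[\theta]\,u^j$ and $Z_{\pi_i}$ is stable under $D[\theta]$, we get
$b(\theta)w\in Z_{\pi_i}$. As $w\notin Z_{\pi_i}$, this forces $\pi_i$ to divide
$b$. Thus $\pi=\theta-\gamma-i$ for a root $\gamma$ of $b$, and $\gamma$ is
rational and $\ge\alpha$.
\end{proof}

In particular $\beta_w\in\Qbb[\theta]$ for every $w\in B$.

\subsection{A linear criterion}\label{ss:criterion}
We need to find entire subspaces of $B_{\le m}$, and $\beta_w$ does not depend
linearly on $w$. We therefore look for one polynomial that serves for all $w$.

Let $I$ be either $[1,\infty)$ or $(0,\infty)$, and write $V^I$ for $V^1$ or
$V^{>0}$ accordingly. Let $w_1,\dots,w_\nu$ be the monomials in $B_{\le m}$. Put
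\[
c=m+1,\qquad \Lambda=(\nu+1)\,c\,\Delta,\qquad
\beta^{[c]}_w=\prod_{k=0}^{c-1}\beta_w(\theta-k),\qquad
\Pi=\prod_{i=1}^\nu\beta^{[c]}_{w_i}.
\]
The polynomial $\Pi$ splits over $\Qbb$. Let $\beta$ be the product of its linear
factors whose root lies in $I$, taken with multiplicity.

\begin{prop}\label{prop:crit}
An element $w\in B_{\le m}$ belongs to $V^I$ if and only if
\begin{equation}\label{eq:crit}
\beta(\theta)\,w\in u^c\,\cA_\Lambda\,B_{\le m}.
\end{equation}
\end{prop}

\begin{proof}
For any $w\in B_{\le m}$, Lemma~\ref{lem:ind} gives
\[
\beta_w(\theta-k)\,u^k\cA_e\,w=u^k\beta_w(\theta)\,\cA_e\,w\subseteq
u^{k+1}\cA_{e+\Delta}\,w.
\]
By induction $\beta_w^{[c]}w\in u^c\cA_{c\Delta}w$. Applying this to each $w_i$,
we find that $\Pi B_{\le m}\subseteq u^c\cA_{\nu c\Delta}B_{\le m}$.

Suppose $w\in V^I$. By Lemma~\ref{lem:roots} all roots of $\beta_w^{[c]}$ lie in
$I$, so the greatest common divisor of $\beta^{[c]}_w$ and $\Pi$ divides $\beta$.
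We can thus write
\[
\beta=A_1\Pi+A_2\,\beta_w^{[c]},\qquad \deg A_1\le c\Delta,\quad
\deg A_2\le\nu c\Delta.
\]
The two inclusions just proved give~\eqref{eq:crit}.

Conversely, suppose that \eqref{eq:crit} holds and $w\notin V^I$. Then $w$ has a
nonzero class in $\Gr_V^\gamma$ for some $\gamma\notin I$; note that $\gamma<1$.
Put $e=c+\Lambda$. Multiplying by $\tau^e$ and clearing denominators, we find
$0\ne q\in S$ such that
\[
q\cdot\tau^e\beta(\theta)w\ \in\sum_{0\le i,j\le\Lambda}
S\,\tau^i\theta^jB_{\le m}
\]
inside $B[s]$. By (V1) and (V3) we have $B_{\le m}\subseteq V^{>-m}$. So the
right-hand side lies in $V^{>-m-\Lambda}[s]=V^{>1-e}[s]$, which is contained in
$V^{>\gamma-e}[s]$. Thus $q$ kills the class of $\tau^e\beta(\theta)w$ in
$\Gr_V^{\gamma-e}[s]$. By Lemma~\ref{lem:tors} this class is zero.

On the other hand, $\beta(\gamma)\ne0$, so $\beta(\theta)$ is invertible on
$\Gr^\gamma_V$ by (V2). And $\tau:\Gr_V^\alpha\to\Gr_V^{\alpha-1}$ is injective
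for every $\alpha<1$, because $t\tau=\theta-1$. So the class is not zero, a
contradiction.
\end{proof}

\subsection{}\label{ss:count}
It remains to count operations.

\begin{prop}\label{prop:V}
The spaces $B_{\le m}\cap V^1$ and $B_{\le m}\cap V^{>0}$ have bases with integer
coefficients, which can be computed in time $L^{O(1)}(md)^{O(n^2)}$.
\end{prop}

\begin{proof}
We have $\nu\le(m+1)^{n+1}$, so $\Lambda\le(md)^{O(n)}$. It suffices to carry out
each of the following steps in time $L^{O(1)}\Lambda^{O(n)}$.

(1) Compute the coordinates of the elements $\theta^jw_i$, $j\le\Lambda$, in the
basis of Lemma~\ref{lem:free}. These elements have total degree at most
$m'=m+\Lambda(d+1)$. The polynomials of degree at most $m'$ in $x,s,\tau$ form a
space of dimension $\Lambda^{O(n)}$. On this space, one application of $\theta$ or
of a $z_i$ multiplies the sum of the absolute values of the coefficients by at most
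$2^L\Lambda^{O(1)}$. So the coefficients of the $\theta^jw_i$, and the entries of
the unitriangular integer matrix~\eqref{eq:triang} in degrees at most $m'$, have
$L\Lambda^{O(1)}$ bits. Solve this system.

(2) For each $w_i$, compute the operator $P_{w_i}$ from the proof of
Lemma~\ref{lem:ind}. This is (LA) with $2n+1$ variables, and with size and degree
$\Lambda^{O(1)}$. Reduce modulo $u$ and make the result monic to obtain
$\beta_{w_i}\in\Qbb[\theta]$.

(3) Find the roots of the $\beta_{w_i}$, which are rational, with their
multiplicities; this takes time polynomial in the size of these polynomials. Form
$\beta$ and clear its denominators.

(4) Multiply~\eqref{eq:crit} by $\tau^{c+\Lambda}$. All the vectors involved then
lie in the $K$-span of $\Lambda^{O(1)}$ of the independent elements $\tau^jx^a$.
By step (1) we know their coordinates, which are polynomials in $\Zbb[z,s]$ of
degree $\Lambda^{O(1)}$. Use (LA) to find polynomial linear forms cutting out the
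right-hand side of~\eqref{eq:crit}. Evaluate them on the left-hand side, with
$w=\sum\lambda_iw_i$, and set the coefficient of every monomial in $z,s$ equal to
zero. This is a system of $\Lambda^{O(n)}$ linear equations over $\Zbb$ in the
$\lambda_i$. By Proposition~\ref{prop:crit}, its complex solutions are the elements
of $B_{\le m}\cap V^I$. Solve it by (LA).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(b)}]
Let $f$ be homogeneous again, and grade $B$ by giving $x_i$ weight $1$ and $\tau$
weight $-d$. The operator $\sum x_i\partial_i+d\theta$ multiplies each monomial by
its weight, so every $V^\alpha$ is a graded subspace. The map $\varepsilon$ sends
elements of weight $k$ to elements of degree $k-d$. Hence the part of $M_{q,l}$ of
degree $-j$ is obtained by using in~\eqref{eq:Mql} only elements
\[
v=\sum_{i\le q}g_i\tau^i,\qquad g_i\text{ homogeneous of degree }(i+1)d-j.
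\]
For $q\le n$ and $1\le l\le n$, both $v$ and $\theta^{l-1}\tau v$ lie in
$B_{\le m}$ with $m=2n(d+1)$. Proposition~\ref{prop:V} turns the conditions
in~\eqref{eq:Mql} into explicit linear equations on $v$, in time
$L^{O(1)}(nd)^{O(n^2)}$. Solve them and apply $\varepsilon$. The case $l=\infty$ is
the same with one condition fewer, and the case $l=0$ needs no computation.
\end{proof}

\section{Polynomial space and intersection cohomology}\label{s:appl}

\subsection{}
The algorithm involves no recursion on the dimension, and for this reason it can
be run in little space.

\begin{corol}\label{cor:pspace}
The numbers $h^{p,q}(H^k_c(X))$ of Theorem~\ref{thm:intro} can be computed in
space polynomial in the length of the input. Deciding whether one of them is at
most a given integer is PSPACE-complete.
\end{corol}

\begin{proof}
Let $T$ be the time bound of Theorem~\ref{thm:intro}; then $\log T$ is polynomial
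in the length of the input. The algorithm has a bounded number of stages. Each
stage consists of at most $T$ independent tasks of size $T^{O(1)}$, of the
following kinds: iterated sums and products of polynomials and matrices, the
linear algebra in (LA), selection of the first item in a list that passes a test,
and finding the rational roots of a univariate polynomial.

After the substitution described in~\S\ref{ss:prel}, all these tasks have uniform
Boolean circuits of depth $(\log T)^{O(1)}$. For determinants, ranks and kernels
see \cite{Ber}, \cite{Mul}, \cite{BGH}. For the roots, use Neff's theorem that the
roots of an integer polynomial can be approximated to a specified precision in NC
(\cite{Nef}). A rational root multiplied by the leading coefficient is an integer,
so it is recovered by rounding, and its multiplicity is read from the derivatives.

Uniform circuits of depth $(\log T)^{O(1)}$ can be evaluated in space
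$(\log T)^{O(1)}$ (\cite{Bor}), which proves the first assertion. For projective
$X$, the number $h^{0,0}(H^0(X))$ counts connected components, so hardness follows
from~\cite{Sch07}.
\end{proof}

\subsection{}
Theorem~\ref{thm:main} uses only the image of $H^k(C_{p,l})$ in $H^k(U_f)$. For
$l=1$ the group itself is also of interest.

\begin{corol}
Let $f$ be as in Theorem~\ref{thm:main}, and let $Z\subseteq\Pbb^{n-1}$ be the
hypersurface it defines. The Hodge numbers of the intersection cohomology $IH^*(Z)$
can be computed in time $L^{O(1)}(nd)^{O(n^2)}$.
\end{corol}

\begin{proof}
Let $\widehat Z\subseteq\Abb^n$ be the cone over $Z$. We have $W_nM=\Cbb[x]$, and
$\Gr^W_{n+1}M$ is the intersection complex of $\widehat Z$ twisted by $(-1)$
(this is dual to the description of the top weight quotient of the constant sheaf
in \cite[\S4.5]{Sai90}). Hence
$\sH^{j+1}(W_{n+1}M)\cong IH^j(\widehat Z)(-1)$ for $j\ge0$. For $j\le\dim Z$, the
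group $IH^j(\widehat Z)$ is the primitive part of $IH^j(Z)$. So by
Proposition~\ref{prop:hodge},
\[
\dim F^pIH^j_{\mathrm{prim}}(Z)=\dim H^{j+1}(C_{p+1,1}).
\]
Theorem~\ref{thm:main}\,(b) and (LA) compute the right-hand side. Since $IH^j(Z)$
is pure of weight $j$, the hard Lefschetz theorem then gives all its Hodge numbers.
\end{proof}

Intersection cohomology is unchanged by finite birational morphisms. The corollary
therefore applies to any projective variety for which the equation of a finite
birational image in $\Pbb^{n-1}$, of codimension one, is known.

\begin{thebibliography}{BGMW}

\bibitem[Alu]{Alu} P.~Aluffi, \emph{The Chern-Schwartz-MacPherson class of an
embeddable scheme}, Forum Math. Sigma \textbf{7} (2019).

\bibitem[Bas]{Bas} S.~Basu, \emph{Computing the first few Betti numbers of
semi-algebraic sets in single exponential time}, J. Symbolic Comput. \textbf{41}
(2006).

\bibitem[Ber]{Ber} S.~J. Berkowitz, \emph{On computing the determinant in small
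parallel time using a small number of processors}, Inform. Process. Lett.
\textbf{18} (1984).

\bibitem[BGMW]{BGMW} E.~Bierstone, D.~Grigoriev, P.~Milman, and J.~W{\l}odarczyk,
\emph{Effective Hironaka resolution and its complexity}, Asian J. Math.
\textbf{15} (2011).

\bibitem[Bla]{Bla} G.~Blanco, \emph{An algorithm for Hodge ideals}, Math. Comp.
\textbf{91} (2022).

\bibitem[Bor]{Bor} A.~Borodin, \emph{On relating time and space to size and
depth}, SIAM J. Comput. \textbf{6} (1977).

\bibitem[BGH]{BGH} A.~Borodin, J.~von zur Gathen, and J.~Hopcroft, \emph{Fast
parallel matrix and GCD computations}, Inform. and Control \textbf{52} (1982).

\bibitem[BC]{BC} P.~B\"urgisser and F.~Cucker, \emph{Counting complexity classes
for numeric computations II: algebraic and semialgebraic sets}, J. Complexity
\textbf{22} (2006).

\bibitem[BCL]{BCL} P.~B\"urgisser, F.~Cucker, and M.~Lotz, \emph{Counting
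complexity classes for numeric computations III: complex projective sets}, Found.
Comput. Math. \textbf{5} (2005).

\bibitem[DK]{DK} V.~I. Danilov and A.~G. Khovanski\u{\i}, \emph{Newton polyhedra
and an algorithm for computing Hodge--Deligne numbers}, Math. USSR-Izv.
\textbf{29} (1987).

\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math.
IH\'ES \textbf{40} (1971) and \textbf{44} (1974).

\bibitem[DD]{DD} P.~Deligne and A.~Dimca, \emph{Filtrations de Hodge et par
l'ordre du p\^ole pour les hypersurfaces singuli\`eres}, Ann. Sci. \'Ecole Norm.
Sup. \textbf{23} (1990).

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds},
Springer, 1990.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer.
Math. Soc. \textbf{1} (1988).

\bibitem[Mul]{Mul} K.~Mulmuley, \emph{A fast parallel algorithm to compute the
rank of a matrix over an arbitrary field}, Combinatorica \textbf{7} (1987).

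\bibitem[Mus]{Mus} M.~Musta\c{t}\u{a}, \emph{Bernstein-Sato polynomials for
general ideals vs.\ principal ideals}, arXiv:1906.03086.

\bibitem[MP19]{MP19} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals}, Mem.
Amer. Math. Soc. \textbf{262} (2019).

\bibitem[MP20]{MP20} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals for
$\Qbb$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma
\textbf{8} (2020).

\bibitem[Nef]{Nef} C.~A. Neff, \emph{Specified precision polynomial root isolation
is in NC}, J. Comput. System Sci. \textbf{48} (1994).

\bibitem[OT]{OT} T.~Oaku and N.~Takayama, \emph{An algorithm for de Rham
cohomology groups of the complement of an affine variety via $D$-module
computation}, J. Pure Appl. Algebra \textbf{139} (1999).

\bibitem[Ola]{Ola} S.~Olano, \emph{Weighted Hodge ideals of reduced divisors},
Forum Math. Sigma \textbf{11} (2023).

\bibitem[Sab87]{Sab87} C.~Sabbah, \emph{$D$-modules et cycles \'evanescents
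(d'apr\`es B.~Malgrange et M.~Kashiwara)}, in G\'eom\'etrie alg\'ebrique et
applications III, Hermann, 1987.

\bibitem[Sab06]{Sab06} C.~Sabbah, \emph{Hypergeometric periods for a tame
polynomial}, Port. Math. \textbf{63} (2006).

\bibitem[Sai88]{Sai88} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS
\textbf{24} (1988).

\bibitem[Sai90]{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS
\textbf{26} (1990).

\bibitem[Sch07]{Sch07} P.~Scheiblechner, \emph{On the complexity of deciding
connectedness and computing Betti numbers of a complex algebraic variety},
J. Complexity \textbf{23} (2007).

\bibitem[Sch12]{Sch12} P.~Scheiblechner, \emph{Castelnuovo--Mumford regularity and
computing the de Rham cohomology of smooth projective varieties}, Found. Comput.
Math. \textbf{12} (2012).

\bibitem[Schu]{Schu} M.~Schulze, \emph{A normal form algorithm for the Brieskorn
lattice}, J. Symbolic Comput. \textbf{38} (2004).

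\bibitem[Wal]{Wal} U.~Walther, \emph{Algorithmic computation of de Rham cohomology
of complements of complex affine varieties}, J. Symbolic Comput. \textbf{29}
(2000).

\end{thebibliography}

\end{document}
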